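\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools,enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tp}{^{\mathsf T}}
\numberwithin{equation}{section}
\begin{document}

\title[The coarsening law for the two-dimensional $O(N)$ model]{The $t^{1/2}$ coarsening law for the two-dimensional $O(N)$ model at low temperature}
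\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, up to logarithmic factors, the predicted rate of phase ordering for the Langevin dynamics of the $O(N)$ ferromagnet on $\Z^2$, for every $N\geq4$ and every small temperature $T>0$. From any initial configuration, the expected energy per site at time $t\geq1$ is at most
\[
    \bigl(t^{-1}+T\bigr)\log^{C}(1/T).
\]
This is false at $T=0$, where spin waves of every wavelength are stationary. For independent uniform initial spins we prove the matching lower bound, and we show that the correlation length is $t^{1/2}$, up to powers of $\log(1/T)$, until the energy reaches its thermal level.

The upper bound rests on a Nash-type inequality between energy and dissipation, which fails at individual configurations but holds after averaging over a short time. Each place where it fails carries an unstable direction at its own length scale. We show that the noise forces a definite amount of dissipation there, at a cost that is only logarithmic in its amplitude.
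\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A ferromagnet that is suddenly cooled from a disordered state becomes ordered gradually, on a length scale $\xi(t)$ that grows with time. This process is called coarsening, or phase ordering. The first problem of the theory is to determine the growth of $\xi(t)$ and the accompanying decay of the energy density $E(t)$; see the review \cite{Bra94}.

The standard model with a continuous symmetry has spins on the unit sphere of $\R^N$ and relaxational dynamics without conservation laws. In dimension $d$, it has neither topological defects nor textures when $N>d+1$. In that case the predicted laws are
\begin{equation}\label{eq:prediction}
    \xi(t)\sim t^{1/2},\qquad E(t)\sim t^{-1},
\end{equation}
see \cite[Section~7.3.2]{Bra94} and \cite[Section~IV\,A]{RB95}. Their derivation assumes that the correlation functions have a scaling form. The assumption is not harmless: for $d=2$ and $N=3$, simulations show that scaling fails \cite{Rut95}.

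The rigorous theory of coarsening rates is largely one-sided. The method of Kohn and Otto \cite{KO02} shows, for many gradient flows, that coarsening cannot be faster than predicted. The opposite bound cannot hold for all solutions, because there are stationary states with fine structure. In the $O(N)$ model, the spin waves
\begin{equation}\label{eq:spin-wave}
    s_x=(\cos kx_1,\ \sin kx_1,\ 0,\dots,0)
\end{equation}
never move at zero temperature. Lower bounds on the rate are known for some mean-field models, under assumptions on the data \cite{Con09}. For models with local interactions, even identifying suitable assumptions is difficult; see \cite{HNV15,Eic18}. Rapid ordering of the two-dimensional Ising model has recently been proved for sufficiently biased initial data \cite{GS26}. For the lattice $O(N)$ dynamics at low temperature, Caputo, Ott and Shapira \cite{COS24} relate the relaxation time to topology in one dimension, and leave quantitative bounds in higher dimensions as an open problem. We are not aware of an earlier proof that the $O(N)$ model with finite $N$ orders at the rate \eqref{eq:prediction} in any dimension $d\geq2$.

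A similar obstruction arises in thermal convection, where the unstable conductive state rules out any deterministic lower bound on heat transport beyond the trivial one. F\"oldes and Park \cite{FP26} overcame it by adding weak noise. They observed that the inequality behind a bound on time averages is needed only after an average over a short time. At the states where it fails pointwise, they recovered it by showing that the noise drives the solution away along an unstable direction. We bring this idea to coarsening. Here the noise is already part of the model, as the heat bath, and we obtain \eqref{eq:prediction} in the whole range $N>d+1$ for $d=2$.

\begin{theorem}[Main result (informal)]
Let $N\geq4$, and quench the $O(N)$ model on $\Z^2$ from infinite temperature to a small temperature $T>0$. Up to powers of $\log(1/T)$,
\[
    E(t)\approx t^{-1}+T\quad\text{for all }t\geq1,\qquad \xi(t)\approx t^{1/2}\quad\text{for }1\leq t\lesssim 1/T.
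\]
The upper bound on the energy holds for every initial configuration.
\end{theorem}

The exponents of $t$ are sharp, and the estimates hold in infinite volume. The temperature enters the rate only through its logarithm. Thus the law at time $t$ is obtained even for noise as weak as $\exp(-t^{o(1)})$.

Our approach is as follows. A decay like $1/t$ would follow from an inequality of the form $(\text{energy})^2\lesssim\text{dissipation}$. We show that it can fail only because of certain dyadic squares, which we call saddles. A saddle of side $r$ has an unstable direction with growth rate of order $r^{-2}$. We then prove that, with probability at least $\frac13$, a saddle causes dissipation of order one within a time of order $r^2$, both up to logarithms. Summing over all positions and scales restores the inequality in a time-averaged form.

In \cite{FP26}, the solution is projected on a fixed unstable eigenfunction, and the nonlinear error must be smaller than the noise. This costs a power of the noise amplitude, which we cannot afford. We instead compare two solutions whose noises differ slightly along the unstable direction. This comparison comes from the work of Jin, Ge, Netrapalli, Kakade and Jordan on nonconvex optimization \cite{JGNKJ17}; see also \cite{Sel23} for escape from saddles in spin glass dynamics. We control the difference of the two solutions through its Rayleigh quotient, as in the logarithmic convexity method of Agmon and Nirenberg \cite{AN67}. The errors are then bounded by the dissipation itself, and the estimate is local and uniform in the scale up to logarithms.

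Three further ingredients have classical origins. The unstable direction is found by averaging the second variation over conformal vector fields of the sphere, as in \cite{Leu82,SU84} for harmonic maps and in \cite{MTG18} for graphs. Our use of small local energy follows Struwe \cite{Str85}. The removal of the fast thermal fluctuations is a version, with values in a group, of the decomposition of Da Prato and Debussche \cite{DPD03}.

\subsection{The main result}\label{subsec:statement}

A \emph{configuration} is a map $s:\Z^2\to\mathbb S^{N-1}\subset\R^N$. We write $y\sim x$ for nearest neighbors and set
\[
    \Delta f_x\coloneqq\sum_{y\sim x}(f_y-f_x),\qquad \abs{\nabla f}_x^2\coloneqq\frac12\sum_{y\sim x}\abs{f_y-f_x}^2 .
\]
The energy density and the force are
\begin{equation}\label{eq:e-G}
    e_x(s)\coloneqq\abs{\nabla s}_x^2=\sum_{y\sim x}(1-s_x\cdot s_y),\qquad
    G_x(s)\coloneqq\Pi_{s_x}\Delta s_x=\Delta s_x+e_x(s)s_x,
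\end{equation}
where $\Pi_p$ is the orthogonal projection onto $p^\perp$. Then $G$ is minus the gradient of the formal Hamiltonian $H=\frac12\sum_xe_x$. The Langevin dynamics at temperature $T$ is the Stratonovich system
\begin{equation}\label{eq:langevin}
    ds_x=G_x(s)\,dt+\sqrt{2T}\circ dW_x\,s_x,\qquad x\in\Z^2 .
\end{equation}
The $W_x$ are antisymmetric $N\times N$ matrices whose entries above the diagonal are independent standard Brownian motions. The generator is $\sum_x(G_x\cdot\nabla_{s_x}+T\Delta_{s_x})$, with the spherical gradient and Laplacian, and it corresponds to the Gibbs weight $\exp(-H/T)$.

Let $\abs x$ be the maximum norm on $\Z^2$, let $B(z,R)\coloneqq\{x:\abs{x-z}\leq R\}$, and put
\[
    K\coloneqq\log(1/T).
\]

\begin{theorem}\label{thm:upper}
For each $N\geq4$ there is $T_0>0$ such that the following holds for $0<T\leq T_0$. For every initial configuration, every $t\geq1$, every $z\in\Z^2$ and every $R\geq\min(t^{1/2},T^{-1/2})$,
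\begin{equation}\label{eq:upper}
    \frac1{\#B(z,R)}\sum_{x\in B(z,R)}\E\,e_x(s(t))\leq K^{65}\bigl(t^{-1}+T\bigr).
\end{equation}
\end{theorem}

In a \emph{quench from infinite temperature}, the initial spins are independent, uniformly distributed, and independent of $W$. In this case we define
\[
    E(t)\coloneqq\E\,e_0(s(t)),\qquad \Gamma(x,t)\coloneqq\E\,s_0(t)\cdot s_x(t),\qquad \xi(t)\coloneqq\min\{\abs x:\Gamma(x,t)\leq\tfrac12\}.
\]

\begin{theorem}\label{thm:quench}
For each $N\geq4$ there is $T_0>0$ such that, for $0<T\leq T_0$, the quench from infinite temperature has the following properties.
\begin{enumerate}[label=(\roman*)]
    \item For every $t\geq1$,
    \[
        K^{-503}\bigl(t^{-1}+T\bigr)\leq E(t)\leq K^{65}\bigl(t^{-1}+T\bigr).
    \]
    \item For $1\leq t\leq T^{-1}K^{-4}$,
    \[
        \Gamma(x,t)\geq1-K^{66}\frac{\abs x^2}t\quad\text{for all }x,\qquad \abs{\Gamma(x,t)}\leq T\quad\text{for }\abs x\geq K^{252}t^{1/2}.
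    \]
\end{enumerate}
\end{theorem}

By part (ii), $K^{-34}t^{1/2}\leq\xi(t)\leq K^{253}t^{1/2}$ in this range of times. In particular, both exponents in \eqref{eq:prediction} are exact in the low-temperature limit.

\begin{corollary}\label{cor:exponents}
Let $N\geq4$, $0<a<1$ and $t=T^{-a}$. Then, as $T\to0$,
\[
    \frac{\log\xi(t)}{\log t}\to\frac12,\qquad\frac{\log E(t)}{\log t}\to-1 .
\]
\end{corollary}

\begin{remark}
The hypothesis $N\geq4$ enters only in Lemma~\ref{lem:unstable}, through a factor $N-3$. For $N=2$, the spin waves \eqref{eq:spin-wave} with $\abs k<\pi/2$ have no unstable direction.
\end{remark}

\begin{remark}
We have not tried to reduce the powers of $K$. The theorems do not cover $T=0$ with random initial data, or dimensions $d\geq3$. They concern the energy and the correlations, and give no bound on a spectral gap.
\end{remark}

Section~\ref{sec:system} replaces \eqref{eq:langevin} by a system with much weaker noise and records its energy inequality. Section~\ref{sec:proof-main} derives Theorem~\ref{thm:upper} from the time-averaged inequality, Proposition~\ref{prop:average}. That proposition is reduced to the escape from a single saddle in Section~\ref{sec:saddles}, and the escape is proved in Section~\ref{sec:escape}. Theorem~\ref{thm:quench} is proved in Section~\ref{sec:quench}. Three technical proofs are postponed to Section~\ref{sec:proofs}, and Appendix~\ref{sec:wellposed} treats well-posedness.

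\subsection{Conventions and notation}\label{subsec:conventions}

The constants $C,c>0$ depend only on $N$ and may vary between occurrences. The threshold $T_0$ is chosen last, so inequalities such as $C\leq K$ and $K^CT^c\leq1$ are used without comment. Sums with no stated range are over $\Z^2$. We set
\[
    \zeta\coloneqq K^2T^{1/2},\qquad\sigma\coloneqq T^4,\qquad\hat f_x\coloneqq\max\{\abs{f_y}:y=x\text{ or }y\sim x\}.
\]

For $L\geq1$, an \emph{$L$-weight} is a positive summable function $\omega$ with $\abs{\log\omega_x-\log\omega_y}\leq\abs{x-y}/L$. The main example is $\omega^{z,L}_x\coloneqq\exp(-\abs{x-z}/L)$, for which
\begin{equation}\label{eq:tail}
    \sum\omega^{z,L}\leq CL^2,\qquad\sum_{\abs{x-z}\geq K^2L}\omega^{z,L}_x\leq T^{100}\qquad\text{if }1\leq L\leq1/T.
\end{equation}

A \emph{dyadic square} is a set $Q=z_Q+\{0,\dots,r_Q-1\}^2$, where the side $r_Q\geq1$ is a power of two and $z_Q\in r_Q\Z^2$. On any lattice square $S$ of side $m\geq1$ we have the standard inequalities
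\begin{align}
    \max_S\abs f^2&\leq C\log(2m)\sum_S\bigl(\abs{\nabla f}^2+m^{-2}\abs f^2\bigr),\label{eq:sobolev}\\
    \sum_S\abs f^4&\leq C\sum_S\abs f^2\ \sum_S\bigl(\abs{\nabla f}^2+m^{-2}\abs f^2\bigr).\label{eq:lady}
\end{align}
The first holds because the effective resistance between two points of $S$ is at most $C\log(2m)$. The second is Ladyzhenskaya's inequality for the piecewise bilinear interpolation of $f$. We also use the exponential martingale inequality: a continuous martingale $M$ with $M_0=0$ and $\langle M\rangle_t\leq b$ satisfies $\PP(\sup_{[0,t]}\abs M\geq a)\leq2\exp(-a^2/2b)$.

\section{The reduced dynamics}\label{sec:system}

\subsection{Three identities}

By \eqref{eq:e-G}, every configuration satisfies $e\leq8$, $\abs G\leq8$ and
\begin{equation}\label{eq:pythagoras}
    \abs{\Delta s}^2=\abs G^2+e^2 .
\end{equation}
Let $v(t)$ be a differentiable path of configurations with bounded velocity. Since $\dot v_x\cdot v_x=0$, we have $\dot e_x=-\sum_{y\sim x}[\dot v_x\cdot(v_y-v_x)+\dot v_y\cdot(v_x-v_y)]$. Hence, for summable $\phi$,
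\begin{equation}\label{eq:energy-identity}
    \sum_x\phi_x\dot e_x=-2\sum_x\phi_x\,\dot v_x\cdot G_x(v)-\sum_x\sum_{y\sim x}(\phi_y-\phi_x)\,\dot v_x\cdot(v_y-v_x).
\end{equation}
Finally, let $v,v'$ be configurations with energy densities $e,e'$. Put $w=v'-v$, $\bar v=\frac12(v+v')$ and $\bar e=\frac12(e+e')$. Then
\begin{equation}\label{eq:difference}
    \bar v\cdot w=0,\qquad G(v')-G(v)=\Delta w+\bar e\,w+(e'-e)\,\bar v,\qquad\abs{e'-e}\leq C\bar e^{1/2}\abs{\nabla w}.
\end{equation}

\subsection{Removing the fast fluctuations}

Thermal fluctuations make $\abs G^2$ of order $T$, which hides the dissipation caused by coarsening once $t\gg T^{-1/2}$. We remove them by passing to a randomly rotating frame at each site. This produces a small additional drift of the following form.

\begin{definition}\label{def:reduced}
An \emph{admissible field} is
\[
    F_x(t,u)=\Pi_{u_x}\sum_{y\sim x}\bigl[a_{xy}(t)(u_y-u_x)+b_{xy}(t)u_y\bigr],
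\]
where the matrices $a_{xy},b_{xy}$ are deterministic and continuous in $t\geq0$, with operator norms $\norm{a_{xy}}\leq\zeta$ and $\norm{b_{xy}}\leq\zeta^2$. A \emph{reduced process} is the solution, from a deterministic configuration, of
\begin{equation}\label{eq:reduced}
    du_x=V_x(t,u)\,dt+\sigma\circ dW_x\,u_x,\qquad V\coloneqq G+F,
\end{equation}
for some admissible $F$.
\end{definition}

Directly from the definition, with $w=u'-u$,
\begin{equation}\label{eq:F-bounds}
    \abs{F(t,u)}\leq C\bigl(\zeta\abs{\nabla u}+\zeta^2\bigr),\qquad
    \abs{F(t,u')-F(t,u)}\leq C\bigl(\zeta\abs{\nabla w}+\zeta\abs{\nabla u}\abs w+\zeta^2\hat w\bigr).
\end{equation}
A time shift of an admissible field is admissible. By the strong Markov property, a statement that holds for all reduced processes can therefore be applied conditionally, starting at any stopping time.

\begin{proposition}\label{prop:frame}
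Let $s$ solve \eqref{eq:langevin} from a deterministic configuration, and let $z\in\Z^2$. On an extension of the probability space there are a process $u$, a $\sigma$-algebra $\mathcal O$, and an event in $\mathcal O$ of probability at least $1-T^{20}$, on which the following hold. Conditionally on $\mathcal O$, the process $u$ has the law of a reduced process on $[0,2\zeta^{-2}]$. Moreover,
\begin{equation}\label{eq:transfer}
    e_x(s(t))\leq2e_x(u(t))+\zeta^2\qquad\text{for }t\leq2\zeta^{-2}\text{ and }\abs{x-z}\leq T^{-2}.
\end{equation}
\end{proposition}

We prove this in Section~\ref{subsec:proof-frame}.

\subsection{The local energy inequality}

Fix $z\in\Z^2$, a length $1\leq L\leq1/\zeta$ and a reduced process $u$. With $\omega=\omega^{z,L}$, define
\begin{equation}\label{eq:E-D}
    \cE(t)\coloneqq\sum\omega\,e(u(t)),\qquad\cD(t)\coloneqq\sum\omega\bigl(\abs{G(u(t))}^2+\abs{V(t,u(t))}^2\bigr).
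\end{equation}

\begin{lemma}\label{lem:energy}
There is a continuous martingale $M$ with $M_0=0$ and $d\langle M\rangle\leq C\sigma^2L^2\,dt$ such that
\begin{equation}\label{eq:energy-ito}
    d\cE\leq\Bigl(-\tfrac12\cD+CL^{-2}(\cE+1)\Bigr)dt+dM .
\end{equation}
In particular,
\begin{equation}\label{eq:energy-mean}
    \E\,\cE(t)+\E\int_0^t\cD\leq C\bigl(\cE(0)+1\bigr)\qquad\text{for }t\leq2L^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use It\^o's formula. The noise contributes the martingale and a drift of size at most $C\sigma^2L^2\leq L^{-2}$. The contribution of $V$ is \eqref{eq:energy-identity} with $\phi=\omega$ and $\dot v=V$. Since $-2V\cdot G=\abs F^2-\abs V^2-\abs G^2$, it is at most
\[
    -\cD+\sum\omega\abs F^2+CL^{-1}\sum\omega\abs V e^{1/2}\leq-\tfrac12\cD+\sum\omega\abs F^2+CL^{-2}\cE .
\]
By \eqref{eq:F-bounds} and $\zeta L\leq1$, we have $\sum\omega\abs F^2\leq CL^{-2}(\cE+1)$. This proves \eqref{eq:energy-ito}, and Gr\"onwall's inequality gives \eqref{eq:energy-mean}.
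\end{proof}

\section{\texorpdfstring{Proof of Theorem~\ref{thm:upper}}{Proof of Theorem 1.2}}\label{sec:proof-main}

The central estimate says that the squared energy density, integrated in time, is controlled by the energy that is available to be dissipated. A spin wave violates it in the absence of noise.

\begin{proposition}\label{prop:average}
For every reduced process, every $z\in\Z^2$ and every $1\leq L\leq1/\zeta$,
\begin{equation}\label{eq:average}
    \E\int_0^{L^2}\sum\omega^{z,L}e(u(t))^2\,dt\leq K^{56}\bigl(\cE(0)+1\bigr).
\end{equation}
\end{proposition}

The proof is given in Section~\ref{sec:saddles}. Since the left side is quadratic in the energy and the right side is linear, iteration removes the dependence on the initial state.

\begin{corollary}\label{cor:down}
In the same setting, $\E\,\cE(t)\leq K^{60}$ for all $t\geq L^2/K^2$.
\end{corollary}

\begin{proof}
Let $Y(t)\coloneqq\E\,\cE(t)+1$ and $\theta\coloneqq L^2/K^3$. For $a\geq0$ and $t\in[a,a+\theta]$, the estimate \eqref{eq:energy-mean} and the Cauchy--Schwarz inequality give
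\[
    Y(a+\theta)^2\leq CY(t)^2\leq CL^2\,\E\sum\omega^{z,L}e(u(t))^2+C .
\]
We average over $t\in[a,a+\theta]$ and apply Proposition~\ref{prop:average} from time $a$. The result is $Y(a+\theta)^2\leq AY(a)$, with $A=CK^{59}$. Since $Y(0)\leq CL^2\leq\exp(K)$, induction gives $Y(j\theta)\leq A\exp(2^{-j}K)$. For $j=\lfloor K\rfloor$ this is at most $2A\leq K^{60}$. For a general $t\geq L^2/K^2$, start the process at time $t-\lfloor K\rfloor\theta\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $L\coloneqq\min(t^{1/2},1/\zeta)$, so that $1\leq L\leq R$. Fix $y\in\Z^2$. We condition on $s(t-L^2)$ and apply Proposition~\ref{prop:frame} and Corollary~\ref{cor:down}, both centered at $y$. This yields
\[
    \sum_{x\in B(y,L)}\E\,e_x(s(t))\leq CK^{60}+C\zeta^2L^2+CT^{20}L^2\leq CK^{60}.
\]
The set $B(z,R)$ is covered by $CR^2/L^2$ sets $B(y,L)$. Hence the left side of \eqref{eq:upper} is at most $CK^{60}L^{-2}\leq CK^{64}(t^{-1}+T)$.
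\end{proof}

\section{\texorpdfstring{Saddles and the proof of Proposition~\ref{prop:average}}{Saddles and the proof of Proposition 3.1}}\label{sec:saddles}

\subsection{Where the pointwise inequality fails}

Given a configuration and a number $\varepsilon>0$, we call a dyadic square $Q$ \emph{heavy} if $\sum_Qe>\varepsilon$. The next lemma fixes $\varepsilon$ for the rest of the paper.

\begin{lemma}\label{lem:static}
There is $\varepsilon\in(0,1)$ such that, for every configuration $s$, every power of two $\ell\geq1$ and every $\ell$-weight $\omega$,
\begin{equation}\label{eq:static}
    \sum\omega\bigl(e^2+\abs{\nabla e^{1/2}}^2\bigr)\leq C\sum\omega\bigl(\abs G^2+\ell^{-4}\bigr)+C\sum_{Q\text{ heavy},\ r_Q\leq\ell}r_Q^{-2}\,\omega_{z_Q}.
\end{equation}
\end{lemma}

Thus only heavy squares prevent the force from controlling $e^2$. Each of them makes the Hessian of $H$ indefinite.

\begin{lemma}\label{lem:unstable}
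Let $N\geq4$. There is $\lambda=\lambda(N)\in(0,1)$ with the following property. If $Q$ is heavy for $s$ and has side $r$, then there is $\psi:\Z^2\to\R^N$, supported in $B(z_Q,Cr)$, with $\psi_x\cdot s_x=0$ for all $x$ and
\begin{equation}\label{eq:unstable}
    \sum\abs\psi^2=1,\qquad\sum\bigl(e(s)\abs\psi^2-\abs{\nabla\psi}^2\bigr)\geq\lambda r^{-2}.
\end{equation}
\end{lemma}

These two lemmas are proved in Sections~\ref{subsec:proof-static} and~\ref{subsec:proof-unstable}. To follow the instability in time, we need the surrounding configuration to have no structure on smaller scales.

\begin{definition}\label{def:saddle}
Let $Q$ be a dyadic square of side $r$, and let $B_Q\coloneqq B(z_Q,5K^7r)$. We call $Q$ \emph{isolated} if it is heavy and no heavy square of smaller side meets $B_Q$. An isolated square is a \emph{saddle} if, in addition, $\sum_{B_Q}\abs G^2\leq r^{-2}$.
\end{definition}

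\begin{proposition}\label{prop:escape}
Let $u$ be a reduced process, and let $Q$ be a saddle of $u(0)$ of side $r\leq K^{-7}/\zeta$. Then
\begin{equation}\label{eq:escape}
    \PP\Bigl(\int_0^{K^2r^2}\sum_{B_Q}\abs{V(t,u(t))}^2\,dt>K^{-24}\Bigr)\geq\frac13 .
\end{equation}
\end{proposition}

Section~\ref{sec:escape} is devoted to its proof.

\subsection{Summing over positions and scales}

\begin{proof}[Proof of Proposition~\ref{prop:average}]
If $L<K^7$, the left side of \eqref{eq:average} is at most $CL^4\leq K^{29}$. Otherwise let $\ell$ be the largest power of two with $\ell\leq L/K^7$, and write $\omega=\omega^{z,L}$. All squares in this proof have side at most $\ell$. There are at most $K$ such sides. For each side $r$, a site belongs to at most $CK^{14}$ of the sets $B_Q$, and $\omega$ varies by a bounded factor on each of them. Therefore, for $f\geq0$,
\begin{equation}\label{eq:overlap}
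    \sum_{Q:\,r_Q=r}\omega_{z_Q}\sum_{B_Q}f\leq CK^{14}\sum\omega f .
\end{equation}

Consider the configuration $u(t)$. If a heavy square $Q$ is not isolated, we move to a smaller heavy square that meets $B_Q$, and we repeat. The side is at least halved at each step. So we stop at an isolated square $Q'$, with $r_{Q'}\leq r_Q$ and $\abs{z_{Q'}-z_Q}\leq12K^7r_Q\leq12L$. A given $Q'$ is reached from at most $CK^{14}$ squares of each side $r\geq r_{Q'}$, and the sum of $r^{-2}$ over these sides is at most $2r_{Q'}^{-2}$. Hence
\[
    \sum_{Q\text{ heavy}}r_Q^{-2}\omega_{z_Q}\leq CK^{14}\sum_{Q\text{ isolated}}r_Q^{-2}\omega_{z_Q}.
\]
An isolated square that is not a saddle satisfies $r_Q^{-2}<\sum_{B_Q}\abs G^2$. By \eqref{eq:overlap}, such squares contribute at most $CK^{15}\cD(t)$ to the last sum. Lemma~\ref{lem:static} now gives
\begin{equation}\label{eq:static-saddles}
    \sum\omega\,e(u(t))^2\leq CK^{29}\cD(t)+CL^2\ell^{-4}+CK^{14}\sum_{Q\text{ saddle of }u(t)}r_Q^{-2}\omega_{z_Q}.
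\end{equation}

Next we apply Proposition~\ref{prop:escape} from time $t$, and then \eqref{eq:overlap}. For each side $r$,
\[
    \sum_{Q:\,r_Q=r}\omega_{z_Q}\,\PP\bigl(Q\text{ is a saddle of }u(t)\bigr)\leq CK^{38}\,\E\int_t^{t+K^2r^2}\cD .
\]
We multiply by $r^{-2}$ and integrate over $t\in[0,L^2]$. Since $K^2r^2\leq L^2$, the result is at most $CK^{40}\,\E\int_0^{2L^2}\cD$. Summing over $r$ and inserting in \eqref{eq:static-saddles}, we find
\[
    \E\int_0^{L^2}\sum\omega\,e^2\,dt\leq CK^{55}\,\E\int_0^{2L^2}\cD+CK^{28}.
\]
Together with \eqref{eq:energy-mean}, this proves \eqref{eq:average}.
\end{proof}

\section{\texorpdfstring{Proof of Proposition~\ref{prop:escape}}{Proof of Proposition 4.4}}\label{sec:escape}

We first show that a path with little dissipation stays regular near $Q$. We then show that two such paths cannot start at a small distance from each other along the unstable direction. Finally, a shift of the noise produces such a pair if \eqref{eq:escape} fails.

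\subsection{Setting}

Write $u^0=u(0)$ and $z=z_Q$, and let $\psi$ be given by Lemma~\ref{lem:unstable} for $u^0$ and $Q$. Set
\[
    R\coloneqq K^7r,\qquad\tau\coloneqq K^2r^2,\qquad h\coloneqq T^2,\qquad\alpha\coloneqq T^6,
\]
and let $\rho$ be the largest power of two with $\rho\leq\max(1,r/K^3)$. Then $B_Q=B(z,5R)$, and
\begin{equation}\label{eq:scales}
    \zeta R\leq1,\qquad r^2\leq\tau\leq1/T,\qquad r^{-1}\leq\rho^{-1}\leq2K^3r^{-1}.
\end{equation}

Let $U_x\in SO(N)$ solve $dU_x=\sigma\circ dW_x\,U_x$ with $U_x(0)=I$. Then $v_x\coloneqq U_x\tp u_x$ solves the random ordinary differential equation
\begin{equation}\label{eq:ode}
    \dot v_x=U_x\tp V_x(t,Uv)\eqqcolon G_x(v)+\widetilde F_x(t,v),
\end{equation}
and $\abs{\dot v_x}=\abs{V_x(t,u)}$. Let $\mathcal N$ be the event that $\norm{U_x(t)-I}\leq T^3$ for all $t\leq\tau$ and $x\in B(z,6R)$. Since $\sigma^2\tau\leq T^7$, the exponential martingale inequality and a union bound give $\PP(\mathcal N)\geq1-T$.

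The right side of \eqref{eq:ode} is a polynomial with bounded coefficients in the values of $U$ and $v$ at $x$ and its neighbors. So $\widetilde F_x$ is bounded and Lipschitz, uniformly in $x$. On $\mathcal N$ and for $x\in B_Q$, the difference $\widetilde F_x-F_x$ and its Lipschitz constant are at most $CT^3\leq\zeta^2$. Consequently, on $\mathcal N$, the field $\widetilde F$ satisfies \eqref{eq:F-bounds} at all sites of $B_Q$.

In the next two lemmas we fix a realization in $\mathcal N$. We call a solution $v$ of \eqref{eq:ode} on $[h,\tau]$ \emph{quiet} if
\begin{equation}\label{eq:quiet}
    \sup_x\abs{v_x(h)-u^0_x}\leq T^{3/2}\qquad\text{and}\qquad\int_h^\tau d_v(t)^2\,dt\leq K^{-24},\quad\text{where }d_v^2\coloneqq\sum_{B_Q}\abs{\dot v}^2 .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{eq:scales}, a quiet solution also satisfies
\begin{equation}\label{eq:quiet-L1}
    \rho^{-1}\int_h^\tau d_v(t)\,dt\leq2K^{-8}.
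\end{equation}

\subsection{Quiet solutions stay regular}

\begin{lemma}\label{lem:persist}
Let $v$ be quiet, let $t\in[h,\tau]$, and let $S$ be a dyadic square of side $\rho$ that meets $B(z,R)$. Then $e=e(v(t))$ and $G=G(v(t))$ satisfy
\begin{gather}
    \sum_Se\abs f^2\leq\frac14\sum_S\abs{\nabla f}^2+C\rho^{-2}\sum_S\abs f^2\qquad\text{for every }f,\label{eq:form}\\
    \sum_S\abs G^2+K^{-1}\max_Se\leq C\bigl(d_v(t)^2+\rho^{-2}\bigr).\label{eq:sup}
\end{gather}
\end{lemma}

\begin{proof}
If $\rho=1$, both claims follow from $e\leq8$ and $\abs G\leq8$. Assume $\rho\geq2$, so that $\rho\leq r/K^3$. Fix $y\in B(z,3R)$.

We apply Lemma~\ref{lem:static} to $u^0$, with $\ell=r/2$ and the weight $\omega^{y,r}$. Because $Q$ is a saddle, all heavy squares in \eqref{eq:static} lie outside $B_Q$. By \eqref{eq:tail}, these squares and the sites outside $B_Q$ contribute at most $CT^{100}$. We obtain $\sum\omega^{y,r}e(u^0)^2\leq Cr^{-2}$. Since $\omega^{y,\rho}\leq\omega^{y,r}$, the Cauchy--Schwarz inequality gives
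\[
    \sum\omega^{y,\rho}e(u^0)\leq C\rho/r\leq CK^{-3}.
\]

Let $g(t)\coloneqq\sum\omega^{y,\rho}e(v(t))$. The first condition in \eqref{eq:quiet} implies $g(h)\leq CK^{-3}$. By \eqref{eq:F-bounds} and \eqref{eq:tail},
\begin{equation}\label{eq:F-local}
    \sum\omega^{y,\rho}\abs{\widetilde F}^2\leq C\bigl(\zeta^2g+\zeta^4\rho^2+T^{100}\bigr).
\end{equation}
We use \eqref{eq:energy-identity} and $-2\dot v\cdot G\leq\abs{\widetilde F}^2$ to get
\[
    \dot g\leq C\bigl(\zeta^2g+\zeta^4\rho^2+T^{100}\bigr)+C\rho^{-1}\bigl(d_v+T^{50}\bigr)g^{1/2}.
\]
Now $\zeta^2\tau\leq K^{-12}$ and $\zeta\rho\leq1$. Integrating, and using \eqref{eq:quiet-L1}, we see that $g_*\coloneqq\max_{[h,\tau]}g$ satisfies $g_*\leq CK^{-3}+CK^{-12}g_*+CK^{-8}g_*^{1/2}$. Therefore,
\begin{equation}\label{eq:small-energy}
    \sum\omega^{y,\rho}e(v(t))\leq CK^{-3}\qquad\text{for all }y\in B(z,3R)\text{ and }t\in[h,\tau].
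\end{equation}

In particular $\sum_Se\leq CK^{-3}$, and \eqref{eq:form} follows from \eqref{eq:sobolev}. The estimate \eqref{eq:small-energy} also shows that no heavy square of $v(t)$ of side at most $\rho$ meets $B(z,3R)$. Choose $y\in S\cap B(z,R)$. From $G=\dot v-\widetilde F$ and \eqref{eq:F-local} we get $\sum\omega^{y,\rho}\abs G^2\leq C(d_v^2+\rho^{-2})$. Lemma~\ref{lem:static}, with $\ell=\rho$ and the weight $\omega^{y,\rho}$, then gives the same bound for $\sum_S\abs{\nabla e^{1/2}}^2$. Applying \eqref{eq:sobolev} to $e^{1/2}$ completes the proof of \eqref{eq:sup}.
\end{proof}

\subsection{Quiet solutions separate}

We use the $K^5r$-weight
\[
    \mu_x\coloneqq\min\Bigl\{1,\ \exp\Bigl(1-\frac{\abs{x-z}}{K^5r}\Bigr)\Bigr\},
\]
and write $\langle f,g\rangle\coloneqq\sum\mu f\cdot g$, $\norm f^2\coloneqq\langle f,f\rangle$ and $\norm{\nabla f}^2\coloneqq\sum\mu\abs{\nabla f}^2$. The weight equals $1$ on the support of $\psi$ and its neighbors. It varies by a factor of at most $2$ on squares of side $\rho$. By \eqref{eq:tail}, its mass outside $B(z,R)$ is at most $CT^{100}$. The operator
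\[
    \Delta_\mu f_x\coloneqq\sum_{y\sim x}\frac{\mu_x+\mu_y}{2\mu_x}(f_y-f_x)
\]
is symmetric for $\langle\cdot,\cdot\rangle$ and satisfies
\begin{equation}\label{eq:Delta-mu}
    \langle\Delta_\mu f,f\rangle=-\norm{\nabla f}^2,\qquad\abs{\Delta f-\Delta_\mu f}\leq C(K^5r)^{-1}\abs{\nabla f}.
\end{equation}

\begin{lemma}\label{lem:separate}
There are no two quiet solutions $v,v'$ with $\norm{v'(h)-v(h)-\alpha\psi}\leq T^{3/2}\alpha$.
\end{lemma}

\begin{proof}
Suppose that $v,v'$ are such solutions. In the notation of \eqref{eq:difference},
\begin{equation}\label{eq:w-equation}
    \dot w=\Delta_\mu w+\bar e\,w+(e'-e)\,\bar v+f,\qquad f\coloneqq(\Delta-\Delta_\mu)w+\widetilde F(t,v')-\widetilde F(t,v).
\end{equation}
Define
\[
    n\coloneqq\norm w^2,\qquad q\coloneqq\langle\bar ew,w\rangle-\norm{\nabla w}^2,\qquad\Lambda\coloneqq q/n .
\]
Since $\bar v\cdot w=0$, we have $q=\langle\dot w-f,w\rangle$. The quadratic form defining $q$ is bounded by $C\norm w^2$, and $\abs{\bar e(h)-e(u^0)}\leq CT^{3/2}$. So \eqref{eq:unstable} implies
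\[
    n(h)\geq\tfrac12\alpha^2,\qquad\Lambda(h)\geq\lambda r^{-2}-CT^{3/2}\geq\tfrac34\lambda r^{-2}.
\]
Let $[h,t_1]\subset[h,\tau]$ be the largest interval on which $\Lambda\geq\frac12\lambda r^{-2}$ and $n\geq\frac14\alpha^2$. All estimates below are on this interval. There $CT^{100}\leq T^{80}n$, which lets us absorb the contribution of the sites outside $B(z,R)$.

\textbf{The gradient of $w$ and the term $f$.} Since $q\geq0$, summing \eqref{eq:form} over $S$ gives
\[
    \norm{\nabla w}^2\leq\langle\bar ew,w\rangle\leq\tfrac12\norm{\nabla w}^2+C\rho^{-2}n .
\]
Hence
\begin{equation}\label{eq:grad-w}
    \norm{\nabla w}^2+\langle\bar ew,w\rangle\leq C\rho^{-2}n .
\end{equation}
By \eqref{eq:Delta-mu}, \eqref{eq:F-bounds} and \eqref{eq:scales}, it follows that
\begin{equation}\label{eq:f-bound}
    \norm f^2\leq C\bigl(K^{-10}r^{-2}\rho^{-2}+\zeta^4+T^{80}\bigr)n\leq CK^{-4}r^{-4}n .
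\end{equation}

\textbf{The derivative of $\Lambda$.} We have $\dot q=2\langle\Delta_\mu w+\bar ew,\dot w\rangle+\sum\mu\abs w^2\dot{\bar e}$. Using \eqref{eq:w-equation} and $\bar v\cdot\dot w=-\dot{\bar v}\cdot w$, we rewrite this as
\[
    \dot q=2\langle\dot w-f,\dot w\rangle+J,\qquad J\coloneqq2\sum\mu\,(e'-e)\,\dot{\bar v}\cdot w+\sum\mu\abs w^2\dot{\bar e}.
\]
With $p\coloneqq\dot w-\frac12f$,
\[
    \langle\dot w-f,\dot w\rangle=\norm p^2-\tfrac14\norm f^2,\qquad
    q\,\langle\dot w,w\rangle=\langle p,w\rangle^2-\tfrac14\langle f,w\rangle^2\leq\norm p^2n .
\]
Since $\dot n=2\langle\dot w,w\rangle$, we conclude that
\begin{equation}\label{eq:Lambda-dot}
    \dot\Lambda\geq-\frac{\norm f^2}{2n}-\frac{\abs J}n .
\end{equation}

\textbf{The term $J$.} We estimate the first sum in $J$ by \eqref{eq:difference}. For the second we use \eqref{eq:energy-identity}, for both $v$ and $v'$, with $\phi=\mu\abs w^2$. This function satisfies $\abs{\phi_y-\phi_x}\leq C\mu_x\hat w_x(\abs{\nabla w}_x+\rho^{-1}\hat w_x)$ for $y\sim x$. We obtain
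\begin{equation}\label{eq:J-pointwise}
    \abs J\leq C\sum\mu\bigl(\abs{\dot v}+\abs{\dot v'}\bigr)\Bigl[\bigl(\abs{G(v)}+\abs{G(v')}\bigr)\abs w^2+\bar e^{1/2}\hat w\bigl(\abs{\nabla w}+\rho^{-1}\hat w\bigr)\Bigr].
\end{equation}
Let $S$ be a dyadic square of side $\rho$ that meets $B(z,R)$, and let $S^*$ be the concentric square of side $\rho+2$. Put $X_S\coloneqq\sum_{S^*}(\abs{\nabla w}^2+\rho^{-2}\abs w^2)$. Then
\[
    \max_S\hat w^2\leq CKX_S,\qquad\sum_S\bigl(\abs{\nabla w}+\rho^{-1}\hat w\bigr)^2\leq CX_S,
\]
where the first bound is \eqref{eq:sobolev}. Write $d\coloneqq d_v+d_{v'}$. By the Cauchy--Schwarz inequality and \eqref{eq:sup}, the square $S$ contributes at most $CK\,d\,(d+\rho^{-1})\,\mu_{z_S}X_S$ to \eqref{eq:J-pointwise}. By \eqref{eq:grad-w}, $\sum_S\mu_{z_S}X_S\leq C\rho^{-2}n$, the sum being over all such squares. Thus
\[
    \frac{\abs J}n\leq CK\rho^{-2}\,d\,(d+\rho^{-1})+T^{80}.
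\]
Now \eqref{eq:scales}, \eqref{eq:quiet} and \eqref{eq:quiet-L1} give
\begin{equation}\label{eq:J-integral}
    \int_h^{t_1}\frac{\abs J}n\,dt\leq CK^7r^{-2}\bigl(K^{-24}+K^{-8}\bigr)+T^{79}\leq CK^{-1}r^{-2}.
\end{equation}

\textbf{Conclusion.} We integrate \eqref{eq:Lambda-dot}, using \eqref{eq:f-bound} and \eqref{eq:J-integral}. On $[h,t_1]$ this gives
\[
    \Lambda\geq\bigl(\tfrac34\lambda-CK^{-1}\bigr)r^{-2}\geq\tfrac23\lambda r^{-2},\qquad
    \frac{\dot n}{2n}\geq\Lambda-\frac{\norm f}{n^{1/2}}\geq\tfrac12\lambda r^{-2}.
\]
So neither condition defining $t_1$ can become an equality, and $t_1=\tau$. It follows that $n(\tau)\geq\frac12T^{12}\exp(\lambda K^2/2)$. On the other hand, $n\leq4\sum\mu\leq CK^{10}r^2\leq1/T$. These bounds are incompatible for small $T$, because $T=\exp(-K)$.
\end{proof}

\subsection{Shifting the noise}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
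Define the antisymmetric matrices $A_x\coloneqq\psi_x(u^0_x)\tp-u^0_x\psi_x\tp$. They satisfy $A_xu^0_x=\psi_x$ and $\sum_{i<j}(A_x^{ij})^2=\abs{\psi_x}^2$. Let $u'$ solve \eqref{eq:reduced} from $u^0$, driven by
\[
    W'_x(t)\coloneqq W_x(t)+\frac{\alpha\min(t,h)}{\sigma h}A_x .
\]
The shift involves finitely many Brownian motions, and its Cameron--Martin norm is $\alpha/(\sigma h^{1/2})=T$. Hence the laws of $u$ and $u'$ differ by at most $T$ in total variation.

Let $v=U\tp u$ and $v'=U\tp u'$, with the same $U$, which is built from $W$. For $t>h$, both solve \eqref{eq:ode}, and $\abs{\dot v'}=\abs{V(t,u')}$. For $t<h$, the equation for $v'$ has the additional term $(\alpha/h)\,U\tp AUv'$. All velocities are bounded, so $v$ and $v'$ stay within $Ch$ of $u^0$ at every site for $t\leq h$. On $\mathcal N$, it follows that
\[
    \abs{U_x\tp A_xU_xv'_x-\psi_x}\leq Ch\abs{\psi_x}\qquad\text{for }t\leq h .
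\]
The field $G+\widetilde F$ is Lipschitz for the norm $\norm\cdot$, with constant $C$. Gr\"onwall's inequality first gives $\norm{v'-v}\leq C\alpha$ on $[0,h]$, and then
\[
    \norm{v'(h)-v(h)-\alpha\psi}\leq Ch\alpha\leq T^{3/2}\alpha .
\]

Let $P$ be the probability that the integral in \eqref{eq:escape} is at most $K^{-24}$. The corresponding event for $u'$ has probability at least $P-T$. If these two events and $\mathcal N$ all occur, then $v$ and $v'$ are quiet, contrary to Lemma~\ref{lem:separate}. Therefore $P+(P-T)+(1-T)\leq2$, and $P\leq\frac12+T\leq\frac23$.
\end{proof}

\section{\texorpdfstring{Proof of Theorem~\ref{thm:quench}}{Proof of Theorem 1.3}}\label{sec:quench}

It remains to show that order does not spread faster than diffusively. The difference of two solutions is amplified at the rate $e+e'$, so we first convert Proposition~\ref{prop:average} into a bound that holds with high probability.

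\subsection{A tail estimate}

\begin{proposition}\label{prop:tail}
Let $s$ solve \eqref{eq:langevin} from any configuration. For $z\in\Z^2$ and $1\leq L\leq1/\zeta$,
\begin{equation}\label{eq:tail-bound}
    \PP\Bigl(\int_{L^2}^{2L^2}\sum\omega^{z,L}e(s(t))^2\,dt>K^{121}\Bigr)\leq T^{10}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:frame}, \eqref{eq:tail} and $\zeta L\leq1$, it is enough to prove the same bound for a reduced process, with $K^{120}$ and $T^{20}$ in place of $K^{121}$ and $T^{10}$. Let $\cE$ be as in \eqref{eq:E-D}.

Consider the times $jL^2/K^2$, for integers $1\leq j\leq K^2$. By Corollary~\ref{cor:down} and Markov's inequality, at each of them $\cE\leq2K^{60}$ with conditional probability at least $\frac12$, given the past up to the preceding time. So this happens for some $j$, except with probability $2^{1-K^2}$. The martingale in Lemma~\ref{lem:energy} satisfies $\abs M\leq1$ on $[0,2L^2]$, except with probability $2\exp(-cT^{-6})$. Outside these two exceptional events, \eqref{eq:energy-ito} and Gr\"onwall's inequality give $\cE\leq K^{61}$ on $[L^2,2L^2]$.

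Let $X(t)\coloneqq\mathbf 1\{\cE(t)\leq K^{61}\}\sum\omega^{z,L}e(u(t))^2$. For $t\geq0$, we apply Proposition~\ref{prop:average} at the first time after $t$ at which $\cE\leq K^{61}$. This shows that $\E[\int_t^{t+L^2}X\mid\mathcal F_t]\leq A\coloneqq2K^{117}$. We now use Khasminskii's argument \cite{Kha59}. Writing the $k$th power of an integral as $k!$ times an integral over ordered times, and conditioning successively, we get $\E(\int_{L^2}^{2L^2}X)^k\leq k!\,A^k$. Hence $\E\exp(\frac1{2A}\int_{L^2}^{2L^2}X)\leq2$, and $\int_{L^2}^{2L^2}X\leq K^{120}$ except with probability $2\exp(-K^3/4)$. The three exceptional probabilities add up to less than $T^{20}$.
\end{proof}

\subsection{The range of influence}

\begin{proposition}\label{prop:influence}
Let $1\leq t\leq\zeta^{-2}$, let $R$ be the power of two in $[K^{251}t^{1/2},2K^{251}t^{1/2})$, and let $\mathbb B\coloneqq[-R,R)^2\cap\Z^2$. Let $s,s'$ be two solutions of \eqref{eq:langevin}, each with initial data independent of its own noise. If their initial data and their Brownian motions agree at all sites of $\mathbb B$, then
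\[
    \PP\bigl(\abs{s_0(t)-s'_0(t)}>T^5\bigr)\leq T^5 .
\]
\end{proposition}

\begin{proof}
Let $w=s'-s$. At the sites of $\mathbb B$, the noise rotates $w_x$ without changing its length. So \eqref{eq:difference} gives, pathwise,
\begin{equation}\label{eq:w-squared}
    \partial_t\abs w^2=\Delta\abs w^2-2\abs{\nabla w}^2+(e+e')\abs w^2\qquad\text{on }\mathbb B .
\end{equation}
Let $\omega\coloneqq\omega^{0,t^{1/2}}$ and $n\coloneqq\sum_{\mathbb B}\omega\abs w^2$, so that $n(0)=0$. Boundary terms will be bounded by multiples of
\[
    \beta\coloneqq\sum_{\abs x\geq R-1}\omega_x\leq\exp(-K^{251}/2).
\]
Put $t_j\coloneqq2^jK^{250}$ for $j\geq0$. From \eqref{eq:w-squared} and $e,e'\leq8$ we get $\dot n\leq C(n+\beta)$, and so $n\leq\exp(CK^{250})\beta$ up to time $\min(t,t_0)$.

There are at most $2K$ indices $j$ with $t_j\leq t$. By Proposition~\ref{prop:tail} and a union bound, we may assume that the integral in \eqref{eq:tail-bound} is at most $K^{121}$ for both $s$ and $s'$, for all these $j$ with $L=t_j^{1/2}$, and for all $z\in\mathbb B$. The excluded event has probability less than $T^5$.

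Fix such a $j$, and let $L=t_j^{1/2}\geq K^{125}$. For $t'\in[t_j,2t_j]$ and $x\in\mathbb B$, define
\[
    \Phi_x(t')\coloneqq C_1\int_{t_j}^{t'}\sum_y\omega^{x,L}_y(e_y+e'_y)^2\leq K^{122},\qquad\mu\coloneqq\omega\exp(-\Phi),
\]
where $C_1$ is a constant chosen below. Since $\Phi_x\leq\exp(\abs{x-y}/L)\Phi_y$, we have $\abs{\Phi_x-\Phi_y}\leq K^{122}\abs{x-y}/L$ on $\mathbb B$. Let $m$ be the largest power of two with $m\leq L/K^{123}$. Then $\abs{\log\mu_x-\log\mu_y}\leq\abs{x-y}/(2m)$ on $\mathbb B$. Summation by parts in \eqref{eq:w-squared} and Young's inequality yield
\begin{equation}\label{eq:mu-derivative}
    \frac d{dt'}\sum_{\mathbb B}\mu\abs w^2\leq\sum_{\mathbb B}\mu\Bigl(-\abs{\nabla w}^2+\bigl(e+e'-\dot\Phi+Cm^{-2}\bigr)\abs w^2\Bigr)+C\beta .
\end{equation}
The box $\mathbb B$ is a union of dyadic squares $S$ of side $m$, on each of which $\mu$ varies by a factor of at most $2$. The Cauchy--Schwarz inequality, \eqref{eq:lady} and Young's inequality give
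\[
    \sum_S\mu(e+e')\abs w^2\leq\sum_S\mu\bigl(\abs{\nabla w}^2+m^{-2}\abs w^2\bigr)+C\sum_S(e+e')^2\ \sum_S\mu\abs w^2 .
\]
We fix $C_1$ so large that $C\sum_S(e+e')^2\leq\dot\Phi_x$ for all $x\in S$. The right side of \eqref{eq:mu-derivative} is then at most $Cm^{-2}\sum_{\mathbb B}\mu\abs w^2+C\beta$. Since $m^{-2}t_j\leq4K^{246}$ and $0\leq\Phi\leq K^{122}$,
\[
    n(t')\leq\exp(CK^{246})\bigl(n(t_j)+\beta\bigr)\qquad\text{for }t'\in[t_j,2t_j].
\]
Iterating over $j$, we arrive at $\abs{w_0(t)}^2\leq n(t)\leq\exp(CK^{250})\beta\leq T^{10}$.
\end{proof}

\subsection{Energy and correlations}

\begin{proof}[Proof of Theorem~\ref{thm:quench}]
The law of $s(t)$ is invariant under the symmetries of the lattice and under $s\mapsto-s$. In particular, the upper bound in (i) follows from Theorem~\ref{thm:upper}. Also, $\E\abs{s_x-s_y}^2=E(t)/2$ for neighbors $x,y$. The sites $0$ and $x$ are joined by a path of at most $2\abs x$ steps, so
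\begin{equation}\label{eq:Gamma-E}
    1-\Gamma(x,t)=\tfrac12\E\abs{s_0(t)-s_x(t)}^2\leq\abs x^2E(t).
\end{equation}
This gives the first estimate in (ii).

Let $t\leq\zeta^{-2}=T^{-1}K^{-4}$, let $R$ and $\mathbb B$ be as in Proposition~\ref{prop:influence}, and let $\abs x\geq2R$. Define $s'$ by resampling the initial spins and the Brownian motions outside $\mathbb B$. Define $s''$ by an independent resampling outside $x+\mathbb B$. The two boxes are disjoint, so $s'_0(t)$ and $s''_x(t)$ are independent, and both have mean zero. By Proposition~\ref{prop:influence},
\[
    \abs{\Gamma(x,t)}\leq\E\abs{s_0(t)-s'_0(t)}+\E\abs{s_x(t)-s''_x(t)}\leq6T^5\leq T .
\]
Since $2R\leq K^{252}t^{1/2}$, this completes (ii). Taking $\abs x=2R$ in \eqref{eq:Gamma-E}, we also get $E(t)\geq1/(8R^2)\geq1/(32K^{502}t)$. This is the lower bound in (i) for $t\leq\zeta^{-2}$.

For larger $t$ we use the thermal energy. It\^o's formula, \eqref{eq:energy-identity} and translation invariance give
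\[
    \dot E=-2\,\E\abs{G_0}^2+2(N-1)T(4-E).
\]
Since $\abs G^2\leq\abs{\Delta s}^2\leq8e$, we have $\dot E\geq T-CE$, and so $E(t)\geq cT$ for $t\geq1$. When $t>\zeta^{-2}$, we have $t^{-1}+T\leq2K^4T$, and the lower bound in (i) follows.
\end{proof}

\section{Proofs of the technical results}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:static}}\label{subsec:proof-static}

\begin{proof}
Let $D_1,D_2$ be the forward difference operators, and let $I\coloneqq\sum_j\sum\omega\abs{\nabla D_js}^2$. The number $e_x^{1/2}$ is the Euclidean norm of the vector $(2^{-1/2}(s_y-s_x))_{y\sim x}$. Hence the triangle inequality gives $\sum\omega\abs{\nabla e^{1/2}}^2\leq CI$. We sum by parts twice, using that $D_j$ commutes with $\Delta$ and that $\abs{\omega_y-\omega_x}\leq C\ell^{-1}\omega_x$ for $y\sim x$. This gives
\[
    I\leq\sum\omega\abs{\Delta s}^2+C\ell^{-1}\sum\omega\,e^{1/2}\Bigl(\abs{\Delta s}+\sum_j\abs{\nabla D_js}\Bigr).
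\]
By Young's inequality, \eqref{eq:pythagoras} and $\ell^{-2}e\leq e^2+\ell^{-4}$, we conclude that
\begin{equation}\label{eq:H2}
    \sum\omega\abs{\nabla e^{1/2}}^2\leq C\sum\omega\bigl(\abs G^2+e^2+\ell^{-4}\bigr).
\end{equation}

Start from the partition of $\Z^2$ into dyadic squares of side $\ell$. Divide every heavy square of side greater than one into four, and repeat as long as possible. Let $S$ be a square of the final partition, of side $m$. If $S$ is not heavy, then \eqref{eq:lady} for $e^{1/2}$ gives
\[
    \sum_Se^2\leq C\varepsilon\sum_S\abs{\nabla e^{1/2}}^2+Cm^{-2}.
\]
If $S$ is heavy, it is a single site, and the same bound holds because $e\leq8$. In all cases, either $m=\ell$, or $S$ is one of the four children of a heavy square of side $2m\leq\ell$. The weight varies by a bounded factor on squares of side at most $\ell$. Multiplying by it and summing over $S$, we get
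\[
    \sum\omega\,e^2\leq C\varepsilon\sum\omega\abs{\nabla e^{1/2}}^2+C\ell^{-4}\sum\omega+C\sum_{Q\text{ heavy},\ r_Q\leq\ell}r_Q^{-2}\omega_{z_Q},
\]
with $C$ independent of $\varepsilon$. All these sums are finite. For small $\varepsilon$, this estimate and \eqref{eq:H2} imply \eqref{eq:static}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:unstable}}\label{subsec:proof-unstable}

\begin{proof}
Let $\varphi$ be a finitely supported real function. For the standard basis $\mathbf e_1,\dots,\mathbf e_N$ of $\R^N$, set $\psi^i_x\coloneqq\varphi_x\Pi_{s_x}\mathbf e_i$. Then $\sum_i\abs{\psi^i_x}^2=(N-1)\varphi_x^2$. For an edge $xy$, put $\kappa=s_x\cdot s_y$. Since $\operatorname{tr}(\Pi_{s_x}\Pi_{s_y})=N-2+\kappa^2$,
\[
\begin{aligned}
    \sum_i\abs{\psi^i_x-\psi^i_y}^2&=(N-2+\kappa^2)(\varphi_x-\varphi_y)^2+(1-\kappa^2)(\varphi_x^2+\varphi_y^2)\\
    &\leq(N-1)(\varphi_x-\varphi_y)^2+2(1-\kappa)(\varphi_x^2+\varphi_y^2).
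\end{aligned}
\]
Summing over the edges, we obtain
\begin{equation}\label{eq:trace}
    \sum_i\sum\bigl(e\abs{\psi^i}^2-\abs{\nabla\psi^i}^2\bigr)\geq(N-3)\sum e\,\varphi^2-(N-1)\sum\abs{\nabla\varphi}^2 .
\end{equation}
For $M_0\geq3$, choose $\varphi=1$ on $B(z_Q,r)$, and
\[
    \varphi_x=\max\Bigl\{0,\ 1-\frac{\log(\abs{x-z_Q}/r)}{\log M_0}\Bigr\}\qquad\text{elsewhere}.
\]
Then $\sum\abs{\nabla\varphi}^2\leq C/\log M_0$, while $\sum e\,\varphi^2>\varepsilon$ because $Q$ is heavy. As $N\geq4$, we can fix $M_0=M_0(N)$ so that the right side of \eqref{eq:trace} is at least $\varepsilon/2$. Since $\sum_i\sum\abs{\psi^i}^2\leq Cr^2$, some nonzero $\psi^i$ satisfies \eqref{eq:unstable} after normalization.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:frame}}\label{subsec:proof-frame}

\begin{proof}
Let $\gamma\coloneqq(2T-\sigma^2)^{1/2}$. On an extended probability space, write $\sqrt{2T}\,W=\gamma W^1+\sigma W^2$, where $W^1,W^2$ are independent copies of $W$. Let $\mathcal O$ be the $\sigma$-algebra generated by $W^1$. Put $L_0\coloneqq\lceil T^{-3}\rceil$, and let $W^\sharp$ be the $(2L_0+1)$-periodic extension of $(W^1_x)_{x\in B(z,L_0)}$. Let $s^\sharp$ solve \eqref{eq:langevin} from $s(0)$, with the noise $\gamma W^\sharp+\sigma W^2$ in place of $\sqrt{2T}\,W$. By \eqref{eq:finite-speed},
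\begin{equation}\label{eq:sharp}
    \abs{s_x(t)-s^\sharp_x(t)}\leq T^{100}\qquad\text{for }t\leq1/T\text{ and }\abs{x-z}\leq T^{-2}+1 .
\end{equation}

\textbf{The frame.} Let $O_x\in SO(N)$ be the periodic solution of the finite system
\begin{equation}\label{eq:O}
    dO_x=O_x\sum_{y\sim x}a_{xy}\,dt+\gamma\circ dW^\sharp_x\,O_x,\qquad O_x(0)=I,
\end{equation}
where $a_{xy}$ and $b_{xy}$ are the antisymmetric and symmetric parts of $O_x\tp O_y-I$. Thus
\begin{equation}\label{eq:a-b}
    \norm{a_{xy}}\leq\norm{O_y-O_x},\qquad b_{xy}=-\tfrac12(O_y-O_x)\tp(O_y-O_x).
\end{equation}
Set $u_x\coloneqq O_x\tp s^\sharp_x$. In the equation for $u$, the terms with $W^\sharp$ cancel. Moreover,
\[
    O_x\tp G_x(s^\sharp)=G_x(u)+\Pi_{u_x}\sum_{y\sim x}(a_{xy}+b_{xy})u_y,
\]
and $a_{xy}u_x$ is orthogonal to $u_x$. Therefore,
\[
    du_x=\Bigl(G_x(u)+\Pi_{u_x}\sum_{y\sim x}\bigl[a_{xy}(u_y-u_x)+b_{xy}u_y\bigr]\Bigr)dt+\sigma\circ d\widetilde W_x\,u_x,\qquad d\widetilde W_x\coloneqq O_x\tp dW^2_x\,O_x .
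\]
The process $O$ is $\mathcal O$-measurable and independent of $W^2$, and conjugation by $O_x$ is an isometry of the antisymmetric matrices. So, conditionally on $\mathcal O$, the family $\widetilde W$ has the law of $W$.

Let $t_*\coloneqq2\zeta^{-2}$. It now suffices to show that, with probability at least $1-T^{20}$,
\begin{equation}\label{eq:O-gradient}
    \norm{O_y(t)-O_x(t)}\leq3KT^{1/2}\qquad\text{for all }y\sim x\text{ and }t\leq t_* .
\end{equation}
Indeed, \eqref{eq:O-gradient} and \eqref{eq:a-b} make the field admissible, once the coefficients are held constant after time $t_*$. Together with \eqref{eq:sharp} they also give $\abs{s_x-s_y}\leq\abs{u_x-u_y}+4KT^{1/2}$ in the required region, which implies \eqref{eq:transfer}.

\textbf{The estimate \eqref{eq:O-gradient}.} Since $O_xa_{xy}=O_y-O_x-O_xb_{xy}$, the It\^o form of \eqref{eq:O} is
\[
    dO_x=(\Delta O_x+Y_x)\,dt+\gamma\,dW^\sharp_x\,O_x,\qquad\norm{Y_x}\leq C\Bigl(T+\max_{y\sim x}\norm{O_y-O_x}^2\Bigr).
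\]
Let $p_t$ be the kernel of $\exp(t\Delta)$ on the torus of period $2L_0+1$. With sums over this torus,
\[
    \int_0^\infty\sum\abs{\nabla p_t}^2\,dt\leq\frac12,\qquad\sum\abs{\nabla p_t}\leq C(1+t)^{-1/2}.
\]
The first bound is the energy identity for the heat equation. The second is the usual gradient estimate on $\Z^2$, which is preserved by periodization. By Duhamel's formula,
\begin{equation}\label{eq:duhamel}
    O(t)=I+\int_0^tp_{t-t'}*Y(t')\,dt'+Z(t),\qquad Z(t)\coloneqq\gamma\int_0^tp_{t-t'}*(dW^\sharp O)(t').
\end{equation}

Consider the grid of times $kT\leq t_*+T$, for integers $k\geq0$. For a grid time $t$ and $y\sim x$, each entry of $Z_y(t)-Z_x(t)$ is the final value of a martingale with quadratic variation at most $CT$. Hence $\norm{Z_y(t)-Z_x(t)}\leq KT^{1/2}$, except with probability $C\exp(-cK^2)$. Over one grid interval, $O_x$ has drift at most $CT$ and quadratic variation at most $CT^2$. So it moves by at most $T^{1/2}$, except with probability $C\exp(-c/T)$. There are at most $CT^{-8}$ pairs of a grid time and an edge of the torus. Thus all these bounds hold simultaneously with probability at least $1-T^{20}$.

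On this event, we show by induction that $\max_{y\sim x}\norm{O_y-O_x}\leq2KT^{1/2}$ at every grid time. This is clear at time $0$. If it holds at all grid times up to $t$, then the bound $3KT^{1/2}$ holds on $[0,t+T]$. By \eqref{eq:duhamel}, at time $t+T$ we then have
\[
    \norm{O_y-O_x}\leq KT^{1/2}+C(1+t_*)^{1/2}K^2T\leq KT^{1/2}+CT^{1/2}\leq2KT^{1/2}.
\]
This closes the induction and proves \eqref{eq:O-gradient}.
\end{proof}

\appendix
\section{Well-posedness and the Markov property}\label{sec:wellposed}

All the spin systems above have the form
\[
    ds_x=V_x(t,s)\,dt+\circ\,dX_x\,s_x .
\]
Here each $X_x$ is an antisymmetric matrix Brownian motion, possibly with a drift. The field $V_x$ is tangent to the sphere, continuous in $t$, and bounded and Lipschitz as a function of the spins at $x$ and its neighbors, uniformly in $x$ and $t$.

Let $U_x\in SO(N)$ solve the linear equation $dU_x=\circ\,dX_x\,U_x$ with $U_x(0)=I$. Then $s$ is a solution if and only if $v=U\tp s$ solves $\dot v_x=U_x\tp V_x(t,Uv)$. For every realization of $U$, Picard iteration in the supremum norm gives a unique global solution of this equation, and tangency keeps each $v_x$ on the sphere. Hence $s$ is an adapted, measurable function of $s(0)$ and $X$. By uniqueness, the solution after a stopping time is the same function of the current configuration and the later increments of $X$, with the field shifted in time. This gives the strong Markov property for \eqref{eq:langevin} and \eqref{eq:reduced}. Uniqueness also shows that the solution map of \eqref{eq:langevin} commutes with the lattice symmetries and with $s\mapsto-s$.

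Finally, suppose that two solutions with $V=G$ have the same initial data and the same noise on $B(z,L_0)$. On this set their difference satisfies $\partial_t\abs{w_x}^2\leq C\abs{w_x}\hat w_x$, and so $\abs{w_x(t)}\leq C\int_0^t\hat w_x$. Iterating this inequality and using $\abs w\leq2$, we obtain
\begin{equation}\label{eq:finite-speed}
    \abs{w_x(t)}\leq\frac{2(Ct)^k}{k!},\qquad k=L_0-\abs{x-z}\geq0 .
\end{equation}

\end{document}
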